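\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\calE}{\mathcal E}
\newcommand{\calO}{\mathcal O}
\newcommand{\hh}{\hat h}
\newcommand{\ess}{\mu^{\rm ess}}
\newcommand{\ov}{\overline}
\newcommand{\op}{\operatorname}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Small points on semiabelian varieties]{Small points on semiabelian varieties, and the height of the extension class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the essential minimum of a transverse subvariety of an arbitrary semiabelian variety over $\Qb$. The bound has no logarithmic loss, and its constant depends only on the dimension. Besides the degree of a hypersurface containing the subvariety, it involves the N\'eron--Tate height of the extension class.

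This second term cannot be omitted: the inequality conjectured for tori and for abelian varieties is false for non-split extensions. On an explicit semiabelian threefold, the optimal lower bound for curves of degree $d$ is $d^{-2/3+o(1)}$, instead of $d^{-1/2}$.
\end{abstract}
\maketitle

\section*{Introduction}
This paper is about the canonical height $\hh$ on a semiabelian variety $G$ over $\Qb$. The essential minimum $\ess(V)$ of an irreducible subvariety $V\subset G$ is the infimum of the $\mu$ for which the points of height at most $\mu$ are dense in $V$. The Bogomolov conjecture says that it vanishes only on torsion translates of subgroups. This was proved by Zhang for tori \cite{Zh92}, \cite{Zh95a}, by Ullmo \cite{Ul} and Zhang \cite{Zh98} for abelian varieties, and by David and Philippon \cite{DP00} in general. A second proof of the general case is due to K\"uhne \cite{Ku}, following work of Chambert-Loir \cite{CL}.

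The effective problem asks how small $\ess(V)$ can be. One assumes that $V\ne G$ is \emph{transverse}, that is, not contained in a translate of a proper algebraic subgroup. One measures $V$ by the obstruction index $\omega(V)$, the least degree of a hypersurface containing it. The expected answer is
\begin{equation}\label{naive}
\ess(V)\ge c/\omega(V).
\end{equation}
For tori this was conjectured by Amoroso and David \cite{AD}, who proved it up to a power of $\log\omega(V)$; see also \cite{AV}. For abelian varieties the conjecture is due to David and Philippon (see \cite{CVV}), who obtained a bound polynomial in the degree \cite{DP02}. Galateau \cite{Ga} proved it up to logarithms when the ordinary primes have positive density. Bounds that are uniform in the ambient group were found by Gao, Ge and K\"uhne \cite{GGK}, and extended to semiabelian varieties by Hultberg \cite{Hu} and by Han, Luo and Yu \cite{HLY}. To our knowledge the correct order of magnitude had not been identified for non-split extensions. We show that it is not given by \eqref{naive}, and we prove a corrected inequality for every $G$.

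\smallskip
Our starting point is the paper of Grushevsky and Zakharov \cite{GZ} on the universal semiabelian variety. They study the ring generated by two theta classes $T_1,T_2$, the Poincar\'e class $P$, and the class of a boundary section, and use it to find a formula for the zero section. A complete proof of that formula is now available \cite{BFIM}, and the double ramification cycle which motivated it has been computed \cite{JPPZ}. We use the same classes, with their canonical metrics, and study their positivity. The classes $T_1\pm P+T_2$ are nef. The boundary sections are not, because their normal bundles are the extension class and its inverse. This is the source of the new term.

\section{Statement of results}
Let $\pi:G\to A$ be an extension of an abelian variety of dimension $g\ge0$ by $\Gm^t$, let $n=g+t$, and let $L$ be a symmetric ample line bundle on $A$. A character $\chi\in\ZZ^t$ gives an extension class $\eta_\chi\in\op{Pic}^0(A)$ and a trivialization $x^\chi$ of $\pi^*\eta_\chi^{-1}$. Let $u_{\chi,v}$ be the logarithm of the canonical $v$-adic norm of $x^\chi$. With the usual weights $n_v$ on the places of a field of definition, put
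$$
h_\chi(x)=\sum_v n_v|u_{\chi,v}(x)|,\qquad \hh(x)=\hh_L(\pi x)+\sum_{i=1}^t h_{\chi_i}(x),
$$
where $\chi_1,\dots,\chi_t$ is the standard basis. This is the canonical height for the standard $(\PP^1)^t$-bundle compactifying $G$, polarized by the boundary plus $\pi^*L$. Degrees refer to this polarization.

The canonical height $\hh_{\eta_\chi}$ is a linear form on $A(\Qb)$. We write $\hh(\eta_\chi)$ for its squared norm with respect to $\hh_L$. Up to normalization, this is the N\'eron--Tate height of $\eta_\chi$ as a point of the dual abelian variety.

Every hypersurface in $G$ has an \emph{equation}
$$
F=\sum_{\chi\in S}f_\chi x^\chi,\qquad 0\ne f_\chi\in H^0(A,N\otimes\eta_\chi),
$$
where $S\subset\ZZ^t$ is finite and non-empty, and $N$ is a line bundle on $A$. We put
$$
\delta(F)=\max_{\chi\in S-S}|\chi|+\frac{N\cdot L^{g-1}}{L^g},\qquad
\eta(F)=\max_{\chi\in S-S}\hh(\eta_\chi),
$$
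omitting the fraction if $g=0$. Up to factors depending on $n$, the number $\delta(F)$ is the degree of the hypersurface divided by the degree of $G$. We normalize $\omega(V)$ as the infimum of $\delta(F)$ over the equations vanishing on $V$.

\begin{thm}\label{thm:main}
There is a constant $c(n)>0$, depending only on $n$, with the following property. If $V\subset G$ is transverse and the equation $F$ vanishes on $V$, then
$$
\ess(V)\ge\frac{c(n)}{\delta(F)+\eta(F)}.
$$
\end{thm}

The term $\eta(F)$ is zero when the extension classes are torsion, and it is always $O_{G,L}(\delta(F)^2)$. This gives the following.

\begin{cor}
Let $V\subsetneq G$ be transverse. Then $\ess(V)\ge c(G,L)/(1+\omega(V))^2$. If $G$ is isogenous to the product of a torus and an abelian variety, then \eqref{naive} holds with $c=c(n)$.
\end{cor}

The next result shows that the quadratic term is really present.

\begin{thm}\label{thm:curves}
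Suppose that $g,t\ge1$, that $A$ is simple, and that $\eta_{\chi_1},\dots,\eta_{\chi_t}$ are linearly independent over $\ZZ$.
\begin{enumerate}
\item Every transverse curve $C\subset G$ satisfies
$$\ess(C)\ge c(G,L)\,(\deg C)^{-2/(2g+t-1)}.$$
\item There is such a $G$, with $g=1$ and $t=2$, containing transverse curves $C$ of arbitrarily large degree with
$$\ess(C)=O\bigl((\deg C)^{-2/3}(\log\deg C)^{4/3}\bigr).$$
\end{enumerate}
For the group in (2), the exponent in (1) is therefore optimal, and \eqref{naive} fails for every $c>0$.
\end{thm}

We deduce Theorem \ref{thm:main} from a statement about complex points. For $\mu>0$ define a Euclidean norm on $\RR^t$ by
\begin{equation}\label{norm}
\|\chi\|^2=\mu^2|\chi|^2+\mu\,\hh(\eta_\chi).
\end{equation}
At a complex embedding $\sigma$, the function $u_\chi$ is the real part of a complex linear form $w_\chi$ on $\op{Lie}G_\sigma$. Let $w_1,\dots,w_t$ be the forms attached to an orthonormal basis for \eqref{norm}. Choose linear coordinates $w_{t+1},\dots,w_n$ on $\op{Lie}A_\sigma$ with $c_1(L)/\mu=\frac i2\sum_{j>t}dw_j\wedge d\ov w_j$. We call $\sum_j|dw_j|^2$ the \emph{$\mu$-metric} on $G_\sigma(\CC)$. Let $K_\sigma\subset G_\sigma(\CC)$ be the maximal compact subgroup, with its Haar probability measure.

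\begin{thm}\label{thm:dense}
Let $V\subset G$ be transverse, and let $\mu>\ess(V)$ be rational. For $r\ge1$, consider the set of points of $K_\sigma$ at distance more than $r$ from $V_\sigma(\CC)$ in the $\mu$-metric. Its measure, averaged over the embeddings $\sigma$ of a field of definition, is at most $c'r^{-\gamma}$, where $c',\gamma>0$ depend only on $n$.
\end{thm}

\begin{rem}
Comparing the curvature measures of several small line bundles is the method of Zhang \cite{Zh92}, \cite{Zh95}, and the difference map was brought in by Ullmo \cite{Ul} and Zhang \cite{Zh98}. Wilms \cite{Wi} applied the arithmetic Hodge index theorem on powers of a curve. Equidistribution of small subvarieties of abelian varieties is due to Baker and Ih \cite{BI} and Autissier \cite{Au}. The point of Theorem \ref{thm:dense} is that the scale is governed by the height of $V$, and not by its degree.
\end{rem}

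Section \ref{sec:notation} recalls the tools from Arakelov theory. In Section \ref{sec:inter} we reduce to curves and prove the arithmetic estimates. In Section \ref{sec:inv} we combine them with Stokes' theorem to prove Theorem \ref{thm:dense}. The lower bounds follow in Section \ref{sec:main}, and the examples are constructed in Section \ref{sec:ex}.

\section{Notation and known results}\label{sec:notation}
Unless stated otherwise, the constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $n$. We use adelic line bundles as in \cite{Zh95}, \cite{YZ}, and divide intersection numbers by the degree of the ground field. A real number $c$ also denotes the trivial bundle with archimedean metrics scaled by $e^{-c}$. A semipositive bundle with ample generic fiber is nef if all points have non-negative height. Products of nef classes are non-negative.

\begin{thm}[{Zhang \cite[\S1]{Zh95}}]\label{zhang}
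Let $\ov N$ be nef, with $N$ ample, on a smooth projective variety over a number field.
\begin{enumerate}
\item For an irreducible subvariety $Y$ of dimension $k$, the essential minimum $e$ of $h_{\ov N}$ on $Y$ satisfies
$$e\le\frac{\ov N^{k+1}\cdot Y}{N^k\cdot Y}\le(k+1)e.$$
\item If $\ov N-c$ is nef for some $c>0$, then for large $m$ the space $H^0(mN)$ has a basis of sections of norm at most $1$ at all places.
\end{enumerate}
\end{thm}

\begin{thm}[{Faltings, Hriljac, Moriwaki, Yuan--Zhang; see \cite[Thm.~1.3]{YZ}}]\label{hodge}
On a smooth, geometrically connected projective variety of dimension $k$, let $\ov M$ be integrable and let $\ov N$ be nef, with $N$ big. If $M\cdot N^{k-1}=0$, then $\ov M^2\cdot\ov N^{k-1}\le0$.
\end{thm}

These numerical inequalities extend by continuity to real combinations of bundles. We normalize $d^c$ by $dd^c\log|z|=\delta_0$. Multiply the archimedean metrics of $\ov M$ by $e^{-\lambda\psi}$, with $\psi$ smooth and real, and take the discriminant in $\lambda$. This gives
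\begin{equation}\label{CS}
\Bigl(\int\psi\,c_1(\ov M)c_1(\ov N)^{k-1}\Bigr)^2\le
\bigl|\ov M^2\cdot\ov N^{k-1}\bigr|\int d\psi\wedge d^c\psi\wedge c_1(\ov N)^{k-1}.
\end{equation}
Here and below the ground field is taken totally imaginary, and \emph{integrals are averaged over the archimedean places $\sigma$}. Functions may be chosen independently at different places.

Fix a transverse $V$ and a rational $\mu>\ess(V)$, and put $\alpha=L/\mu$. A class $\beta\in\op{NS}(A)_\RR$ has a canonical symmetric adelic lift $\ov\beta$, which is nef if $\beta$ is nef. Let $\langle\ ,\ \rangle$ be the scalar product on $A(\Qb)\otimes\RR$ with $|a|^2=\hh_\alpha(a)$. Define $y_\chi$ by $\hh_{\eta_\chi}(a)=\langle a,y_\chi\rangle$. By \eqref{norm} we have $|y_\chi|\le\|\chi\|$.

On $\PP(\calO\oplus\eta_\chi)$, let $\ov M_\chi$ be the sum of the two boundary sections, with Green functions $|u_{\chi,v}|$; see \cite{CL}, \cite{Ku}. We extend this to $\chi\in\QQ^t$ by homogeneity. Its height is $h_\chi\ge0$ away from the boundary, and $\pm\langle a,y_\chi\rangle$ at the two boundary points over $a\in A$. For ample $\beta$ the bundle $\ov M_\chi+\ov\beta$ is semipositive, since its local potential is the maximum of potentials of the canonical metrics on $\beta\pm\eta_\chi$. Hence, for nef $\beta$,
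\begin{equation}\label{nef}
\ov M_\chi+\ov\beta+c\ \text{ is nef if }\ |\langle a,y_\chi\rangle|\le\hh_\beta(a)+c\ \text{ for all }a.
\end{equation}

Finally, an irreducible subvariety is transverse if and only if no non-zero invariant $1$-form vanishes on it. Indeed, the subgroup generated by its differences is the image of one of its powers under an alternating sum map.

\section{Intersection theory on a curve and on its square}\label{sec:inter}

\begin{prop}\label{cut}
There are a transverse curve in $V$ and a sequence of distinct points $x_k$ on it such that $\hh_\alpha(\pi x_k)\ll1$ and $h_\chi(x_k)\ll\|\chi\|$ for all $\chi\in\QQ^t$.
\end{prop}
\begin{proof}
Choose a basis $\chi'_1,\dots,\chi'_t$ of $\QQ^t$ that is nearly orthonormal for \eqref{norm}. Integer multiples of these characters define an isogeny from $G$ onto the open part $G'$ of a $(\PP^1)^t$-bundle over $A$. On this bundle put
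$$\ov N=\sum_j\ov M_{\chi'_j}+(t+1)\ov\alpha+t+2.$$
Then $N$ is ample, and $\ov N-2$ is nef by \eqref{nef}. For $Y$ of dimension $k$ put $h(Y)=\ov N^{k+1}\cdot Y/N^k\cdot Y$. If $Y$ is the closure of the image of $V$, then $h(Y)\ll1$ by Theorem \ref{zhang}(1).

Suppose that $Y\cap G'$ is transverse and that $k\ge2$. Choose tangent vectors spanning $\op{Lie}G'$, at $n$ distinct smooth points of $Y\cap G'$. For large divisible $m$, some section of $mN$ cuts $Y$ in a divisor that is smooth at these points and tangent to these vectors. The existence of such spanning vectors is an open condition on the section. By Bertini's theorem, a general section thus cuts out an integral $Y'$ with $Y'\cap G'$ transverse.

By Theorem \ref{zhang}(2), $H^0(mN)$ has a basis of norm at most $1$ at the finite places and at most $e^{-m}$ at the infinite ones. Its linear combinations with roots of unity as coefficients are Zariski dense, and for large $m$ they have norm at most $1$ everywhere. We take our general section among them, and then $h(Y')\le h(Y)$.

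Repeating this, we reach a transverse curve with $h\ll1$. By Theorem \ref{zhang}(1) it has infinitely many points of $\ov N$-height $\ll1$. All summands of $\ov N$ have non-negative height on $G'$, and $h_\chi$ is a seminorm in $\chi$. It remains to lift the curve to $V$.
\end{proof}

Let $C$ be the smooth projective model of this curve, and let $X$ be the disjoint union over $\sigma$ of the sets of complex points of $C$ that map to $G$. For a function $\psi$ put $\calE(\psi)=\int d\psi\wedge d^c\psi$.

\subsection{Degrees}
Write the divisor of $x^\chi$ on $C$ as $\sum_p(\chi\cdot o_p)\,p$, with $o_p\in\ZZ^t$. The degree of $M_\chi$ on $C$ is
$$d(\chi)=\sum_p|\chi\cdot o_p|.$$
This is a norm on $\RR^t$. Otherwise some $x^\chi$ with $0\ne\chi\in\ZZ^t$ has neither zeros nor poles. Since $\pi(C)$ generates $A$, the class $\eta_\chi$ is then torsion. A power of $x^\chi$ is then a character of $G$ that is constant on $C$, contradicting transversality.

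By John's theorem there are an orthonormal basis $e_1,\dots,e_t$ for \eqref{norm}, and numbers $a_1,\dots,a_t>0$, with
\begin{equation}\label{john}
d\Bigl(\sum\xi_je_j\Bigr)\asymp\Bigl(\sum a_j^2\xi_j^2\Bigr)^{1/2}.
\end{equation}
We use this basis to define $w_1,\dots,w_t$, and put $u_j=\op{Re}w_j$.

For the abelian directions we use the Matsusaka endomorphism $\mathsf m\in\op{End}(A)_\QQ$. Up to sign it is the composite $A\to A^\vee\to\op{Pic}^0(C)\to A$, where the first map is given by $\alpha$. It is symmetric for the Rosati involution, and its analytic representation is the Hermitian matrix $(\frac i2\int_{C_\sigma}dw_j\wedge d\ov w_l)_{j,l>t}$; see \cite[\S5.4, \S11.6]{BL}. Its eigenvalues $a_{t+1},\dots,a_n$ are positive and independent of $\sigma$. We choose the coordinates so that
\begin{equation}\label{diag}
\frac i2\int_{C_\sigma}dw_j\wedge d\ov w_l=a_j\delta_{jl}\qquad(j,l>t).
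\end{equation}
For an eigenvalue $a$, the spectral projector $\mathsf p_a\in\RR[\mathsf m]$ corresponds to a nef class $\theta_a\in\op{NS}(A)_\RR$. Its height is $|\mathsf p_a(\cdot)|^2$, its curvature is $\frac i2\sum_{j>t,\,a_j=a}dw_j\wedge d\ov w_j$, and its degree on $C$ is $\asymp a$.

\subsection{Small classes on $C$}
We say that an adelic class on $C$ has \emph{size $(d,e)$} if it is a difference of two nef classes, each of degree $\ll d$ and of height $\ll e$ at all the points $x_k$. For example, $\ov\theta_a$ has size $(a,1)$.

\begin{lem}\label{size}
If $\ov N$ and $\ov N'$ have sizes $(d,e)$ and $(d',e')$, then $|\ov N\cdot\ov N'|\ll de'+d'e$.
\end{lem}
\begin{proof}
We may assume that both are nef. By Theorem \ref{zhang}(1),
$$2dd'\,\ov N\cdot\ov N'\le(d'\ov N+d\ov N')^2\ll dd'(d'e+de').\qedhere$$
\end{proof}

For nef $\ov N$, all terms on the right of the following formula are non-negative:
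\begin{equation}\label{local}
\ov M_\chi\cdot\ov N=\sum_p|\chi\cdot o_p|\,h_{\ov N}(p)+\sum_vn_v\int_{C_v}|u_{\chi,v}|\,c_1(\ov N)_v .
\end{equation}
The next proposition is where the second term of \eqref{norm} is needed.

\begin{prop}\label{boundary}
For $0\ne\chi\in\QQ^t$, the class $\ov M_\chi$ has size $(d(\chi),\|\chi\|)$. Moreover
\begin{equation}\label{apriori}
\langle\mathsf my_\chi,y_\chi\rangle\ll\|\chi\|\,d(\chi).
\end{equation}
\end{prop}
\begin{proof}
Put $\rho=\|\chi\|$, $y=y_\chi$ and $\beta=\rho^{-1}\sum_a|\mathsf p_ay|^2\theta_a$. Then $\hh_\beta\le\rho\,\hh_\alpha$ and $\rho\deg\beta\asymp\langle\mathsf my,y\rangle$. For $z\in A(\Qb)$ and $\lambda>0$,
\begin{equation}\label{amgm}
|\langle z,y\rangle|\le\sum_a|\mathsf p_az|\,|\mathsf p_ay|\le\lambda\hh_\beta(z)+g\rho/\lambda.
\end{equation}
So $\ov N=\ov M_\chi+\ov\beta+g\rho$ is nef by \eqref{nef}. Both $\ov N$ and $\ov\beta+g\rho$ have height $\ll\rho$ at the $x_k$. It remains to show that $\deg\beta\ll d(\chi)$.

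The divisor of $x^\chi$ represents $\eta_\chi^{-1}|_C$, so $\sum_p(\chi\cdot o_p)\pi(p)=\pm\frac12\mathsf my$. Pair this with $y$, and apply \eqref{amgm} and \eqref{local}:
$$
\rho\deg\beta\ll\sum_p|\chi\cdot o_p|\,|\langle\pi(p),y\rangle|\le\lambda\,\ov M_\chi\cdot\ov\beta+g\rho\,d(\chi)/\lambda .
$$
By Lemma \ref{size} we have $\ov M_\chi\cdot\ov\beta\le\ov N\cdot\ov\beta\ll\rho(d(\chi)+\deg\beta)$. For $\lambda$ small in terms of $n$, the term $\deg\beta$ is absorbed on the left.
\end{proof}

For $c\in\RR$, replace the archimedean Green functions of $\ov M_\chi$ by $|u_\chi+c|+|c|$. This preserves semipositivity and raises heights by an amount between $0$ and $2|c|$. The resulting class $\ov M_{\chi,c}$ has size $(d(\chi),\|\chi\|+|c|)$ and curvature $dd^c|u_\chi+c|$.

Let $a_*=\max_{1\le j\le n}a_j$. Either some $\ov\theta_a$, or some $\ov M_\chi$ with $\|\chi\|\le1$, has degree $\asymp a_*$. Dividing it by its degree, we get a class $\ov N_0$ of degree $1$ and size $(1,1/a_*)$. Its archimedean curvature $\nu$ is a probability measure on each component of $X$.

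\begin{prop}\label{compare}
Let $\ov N$ have size $(d,e)$. For real $\psi\in C_c^\infty(X)$ and $\chi'\in\RR^t$,
\begin{align}
\Bigl|\int\psi\,c_1(\ov N)-\deg N\int\psi\,\nu\Bigr|^2&\ll d\,(e+d/a_*)\,\calE(\psi),\label{comp}\\
\int|u_{\chi'}|\,|c_1(\ov N)|&\ll d\,\|\chi'\|+d(\chi')\,e.\label{moment}
\end{align}
In particular $\int|u_j|\,\nu\ll1$ for $j\le t$.
\end{prop}
\begin{proof}
For \eqref{comp}, apply \eqref{CS} and Lemma \ref{size} to $\ov N-(\deg N)\ov N_0$. For \eqref{moment} with $\chi'$ rational, apply \eqref{local}, Lemma \ref{size} and Proposition \ref{boundary} to the two nef parts of $\ov N$. Real $\chi'$ follow by Fatou's lemma.
\end{proof}

The positive measure $dd^c|u_\chi+c|$ on $X$ depends weakly continuously on $(\chi,c)$. So \eqref{comp} and \eqref{moment} hold for it when $\chi$ is real as well, with $d(\chi)$ as its degree. Its mass is at most $d(\chi)$.

\subsection{The Poincar\'e class}
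The forms $dw_j\wedge d\ov w_l$ are in general not combinations of curvatures of line bundles on $A$. We reach them through $C\times C$.

\begin{prop}\label{square}
Let $\beta\ne0$ be a nef class on $A$, with curvature $\frac i2\sum dz_j\wedge d\ov z_j$. Let $d$ be its degree on $C$, and suppose that $\hh_\beta(\pi x_k)\ll e$. Let $\phi$ be smooth and real, with $|\phi|\ll1$ and $\int_{C_\sigma}\phi\,c_1(\ov\beta)=0$ for every $\sigma$. Then
$$
\op{average}_\sigma\ \sum_{j,l}\Bigl|\int_{C_\sigma}\phi\,dz_j\wedge d\ov z_l\Bigr|^2\ll\bigl(d^3e\,\calE(\phi)\bigr)^{1/2}.
$$
\end{prop}
\begin{proof}
On $C\times C$ let $T_1,T_2$ be the two pullbacks of $\beta$, let $T=T_1+T_2$, and let $P$ be the Poincar\'e class. Thus $\ov T\pm\ov P$ are the pullbacks of $\ov\beta$ under the sum and difference maps, and they are nef. We use the same letters for curvature forms.

Put $\ov N=\ov T+\ov P/2$. It is nef with $N$ ample, and $T/2\le N\le3T/2$ as forms. Put $\ov M=\ov P-\lambda\ov N$, where $\lambda=P\cdot N/N^2$. If primes refer to the second factor, then
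$$
P\wedge T=0,\qquad
P\wedge P=-2\sum_{j,l}\bigl(\tfrac i2dz_j\wedge d\ov z_l\bigr)\wedge\bigl(\tfrac i2dz'_l\wedge d\ov z'_j\bigr).
$$
Hence $-2\le\lambda\le0$ and
$$M\wedge N=(\tfrac12-\tfrac\lambda4)\,P\wedge P-\lambda\,T\wedge T.$$
The number $\ov M^2\cdot\ov N$ is a bounded combination of triple products of the classes $\ov T\pm\ov P$. Each of these lies between $0$ and $(2\ov T)^3=48\,d\,(\ov\beta^2\cdot C)\ll d^2e$.

Now apply \eqref{CS} to $\psi=\phi(x)\phi(x')$. The term $T\wedge T$ contributes nothing. The term $P\wedge P$ gives the left side of the proposition, up to a factor of absolute value $\asymp1$. Finally $\int d\psi\wedge d^c\psi\wedge N\ll d\,\calE(\phi)$.
\end{proof}

\section{Almost translation-invariant measures}\label{sec:inv}
We smooth $\nu$ by a Gaussian that spreads in the $j$-th direction at a rate set by $a_j$, and show that the result hardly changes. Fix $R\ge2$. For $s\ge0$ put
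$$
\rho_j=R+sa_j,\qquad b_j=\frac{sa_j}{\rho_j},\qquad
W_j=\begin{cases}w_j/\rho_j,&j\le t,\\ w_j/\sqrt{\rho_j},&j>t.\end{cases}
$$
For $j\le t$ write $W_j=U_j+i\Theta_j$. These coordinates split $G_\sigma(\CC)$ as $\RR^t\times K_\sigma$, with the $U_j$ on the first factor. We write $\partial_j$ for $\partial/\partial\Theta_j$ if $j\le t$, and for either real partial derivative in $W_j$ if $j>t$.

Let $\kappa_s=\prod_{j\le t}\kappa(U_j)$. Here $\kappa$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\begin{prop}\label{invariance}
Let $s>0$, and let $I$ be a non-empty set of the form $\{j:a_j\ge a\}$. Put $b=\min_{j\in I}b_j$. Let $\varepsilon\le1$ satisfy $1/\rho_j\le\varepsilon$ for $j\in I$, and $b_j\le\varepsilon$ for $j\notin I$. Let $\phi$ be a smooth real function on $\bigsqcup K_\sigma$ whose derivatives of order at most two in the coordinates $W$ are $\ll1$. Then
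$$
\Bigl|\int\kappa_s\,\partial_j\phi\ \nu\Bigr|\ll b^{-2}\varepsilon^{1/4}\qquad(j\in I).
$$
\end{prop}

\begin{proof}
Let $I'$ and $I''$ consist of the indices $j\le t$ and $j>t$ in $I$. For a $1$-form $\zeta$ on $X$, let $|\zeta|^2$ be the measure $\zeta\wedge*\ov\zeta$. We first rescale the estimates of Section \ref{sec:inter}, and then apply Stokes' theorem once for $I''$ and once for $I'$.

\smallskip
\emph{Rescaled estimates.} We have
\begin{equation}\label{area}
s\int_{|U_j|\le2}|dW_j|^2\ll b_j\quad(j\le t),\qquad s\int|dW_j|^2\ll b_j\quad(j>t).
\end{equation}
The first bound follows by integrating the mass of $dd^c|U_j+c|$ over $|c|\le2$, and the second is \eqref{diag}. Put $\Phi=\kappa_s\phi$. From now on $\psi$ denotes any first derivative of $\Phi$ in the coordinates $W$, restricted to $X$. It has compact support and is $\ll1$, and $s\,\calE(\psi)\ll1$ by \eqref{area}.

Let $d_*=a_*/(R+sa_*)$. Then $a_j/\rho_j\le d_*\le1/s$ for all $j$, and $d_*/a_*\le\varepsilon$. So for a class $\ov N$ of size $(\lambda d_*,\lambda\varepsilon+|c|)$, and for $j\in I'$, Proposition \ref{compare} gives
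\begin{align}
s\int\psi\,c_1(\ov N)&=s\deg N\int\psi\,\nu+O\bigl(\sqrt{\lambda(\lambda\varepsilon+|c|)}\bigr),\label{comp2}\\
s\int|U_j|\,|c_1(\ov N)|&\ll\lambda\varepsilon+|c|.\label{moment2}
\end{align}

\smallskip
\emph{Abelian directions.} Suppose that $I''\ne\emptyset$. The form $\frac i2\sum_{j\in I''}dW_j\wedge d\ov W_j$ is the curvature of a positive combination $\beta$ of the $\theta_a$, which has size $(d_*,\varepsilon)$. Subtract from $\psi$ its mean for $c_1(\ov\beta)$ on each $C_\sigma$, and apply Proposition \ref{square}. Then compare the mean with $\int\psi\,\nu$ by \eqref{comp2}. With \eqref{diag}, this gives
\begin{equation}\label{iso}
s\int\psi\,\tfrac i2dW_j\wedge d\ov W_l=\delta_{jl}\,b_l\int\psi\,\nu+O(\varepsilon^{1/4})\qquad(j,l\in I'').
\end{equation}

Fix $l\in I''$ and expand the identity $s\int d\Phi\wedge d\ov W_l=0$. The coordinates outside $I$ contribute $O(\varepsilon^{1/2})$, by \eqref{area} and Cauchy--Schwarz. For $j\in I'$ we have $d\Theta_j\wedge d\ov W_l=-i\,dU_j\wedge d\ov W_l$ on the curve, and
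$$
s\int\psi\,dU_j\wedge d\ov W_l=-s\int U_j\,d\psi\wedge d\ov W_l=O(\varepsilon^{1/2}).
$$
The last step uses \eqref{moment2} for $\ov\beta$, and $U_j^2\le2|U_j|$ on the support of $\psi$. By \eqref{iso}, what remains is
$$b_l\int\frac{\partial\Phi}{\partial W_l}\,\nu=O(\varepsilon^{1/4}).$$
This proves the proposition for $I''$.

\smallskip
\emph{Toric directions.} Suppose that $I'\ne\emptyset$. Put
$$
U=(U_j)_{j\in I'},\qquad \ell=\sqrt\varepsilon,\qquad \Psi=\sqrt{\ell^2+|U|^2},\qquad B=U/\Psi,
$$
and let $q=\sum_{j\in I'}|dU_j|^2-|B\cdot dU|^2$. The matrix $1-BB^T$ has eigenvalues in $[0,1]$, and $dB=(1-BB^T)\,dU/\Psi$. Therefore
$$
2\pi\,dd^c\Psi=q/\Psi,\qquad |dB_l|^2\le q/\Psi^2 .
$$
Let $\xi_0$ and $\xi=(\xi_j)_{j\in I'}$ be independent standard Gaussians, and let $\mathbf E$ denote $\sqrt{\pi/2}$ times the expectation. Then
\begin{equation}\label{gauss}
\Psi=\mathbf E\,|\xi\cdot U+\ell\xi_0|,\qquad
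U_jB_l=\mathbf E\bigl[(\xi_j\xi_l-\delta_{jl})\,|\xi\cdot U+\ell\xi_0|\bigr].
\end{equation}
The second formula follows by applying $U_j\partial/\partial U_l$ to the first and integrating by parts in $\xi_j$.

Estimates \eqref{comp2} and \eqref{moment2} apply to $dd^c|\xi\cdot U+\ell\xi_0|$, with $\lambda=|\xi|$ and $c=\ell\xi_0$. Its degree is $\sum_p|\xi\cdot O_p|$, where $O_p=(e_j\cdot o_p/\rho_j)_{j\in I'}$. Since $\Psi\le\ell+\sum_{j\in I'}|U_j|$, taking expectations gives
\begin{equation}\label{q}
s\int q/\Psi\ll1,\qquad s\int q\ll\ell .
\end{equation}

Next, $2\pi\,d^c(U_jB_l)=B_l\,d\Theta_j+U_j*dB_l$, and $|U_j\,dB_l|^2\le q$. Integrating by parts and using \eqref{q}, \eqref{gauss} and \eqref{comp2}, we find for $j,l\in I'$ that
\begin{equation}\label{stress}
\begin{aligned}
s\int\psi\,dB_l\wedge d\Theta_j&=2\pi s\int\psi\,dd^c(U_jB_l)+O(\varepsilon^{1/4})\\
&=2\pi\,\Xi_{jl}\int\psi\,\nu+O(\varepsilon^{1/4}).
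\end{aligned}
\end{equation}
Here $\Xi=s\sum_{O_p\ne0}O_pO_p^T/|O_p|$, by \eqref{gauss} with $\ell=0$. Cauchy--Schwarz and \eqref{john} give
$$
\xi^T\Xi\,\xi\ge\frac{(s\sum_p|\xi\cdot O_p|)^2}{s\sum_p|O_p|}\gg b^2|\xi|^2 .
$$

Fix $l\in I'$ and expand the identity $s\int dB_l\wedge d\Phi=0$. Apart from the terms \eqref{stress}, there are three kinds.
\begin{itemize}
\item The coordinates outside $I$ contribute $O(\sqrt{\varepsilon/\ell})$. This follows from \eqref{area}, because $s\int|dB_l|^2\ll1/\ell$ by \eqref{q}.
\item For $j\in I'$, the derivative $\partial\Phi/\partial U_j$ is supported where $\Psi\ge1$. There $|dB_l|^2\le q$, so these terms contribute $O(\sqrt\ell)$.
\item For $j\in I''$ we have $s\int\psi\,dB_l\wedge dW_j=-s\int B_l\,d\psi\wedge dW_j$, and likewise for $d\ov W_j$. Since $B_l^2\le|U_l|/\ell$, this is $O(\sqrt{\varepsilon/\ell})$ by \eqref{moment2}.
\end{itemize}
All three are $O(\varepsilon^{1/4})$. Thus $\sum_{j\in I'}\Xi_{jl}\int\partial_j\Phi\ \nu=O(\varepsilon^{1/4})$ for each $l$, and inverting $\Xi$ finishes the proof.
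\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $f:\bigsqcup K_\sigma\to[0,1]$ be measurable. Let $f_s$ be its convolution with the standard Gaussian in the coordinates $W$ at time $s$. Its derivatives of order at most three in these coordinates are $\ll1$. Put $J(s)=\int\kappa_sf_s\,\nu$. Differentiating, and using $\int|u_j|\,\nu\ll1$ for the derivative of $\kappa_s$, we get
\begin{equation}\label{deriv}
|sJ'(s)|\ll\sum_j\frac{b_j}{\rho_j}+\sum_jb_j\Bigl|\int\kappa_s\,\partial_j^2f_s\ \nu\Bigr|,
\end{equation}
where both real derivatives are included for $j>t$. Put
$$
\tau=\tau(s)=\frac1R\,\max_j\ \min\Bigl(\frac{sa_j}R,\frac R{sa_j}\Bigr)<1 .
$$
Then $b_j/\rho_j\le\tau$ for all $j$.

Let $\gamma_k=\frac12\,12^{k-n-1}$. One of the $n+1$ intervals $(\tau^{\gamma_{k+1}},\tau^{\gamma_k}]$, $0\le k\le n$, contains no $b_j$. For this $k$ put
$$I=\{j:b_j>\tau^{\gamma_k}\},\qquad\varepsilon=\tau^{\gamma_{k+1}}.$$
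If $j\notin I$, then $b_j\le\varepsilon$. If $j\in I$, then $1/\rho_j\le\tau^{1-\gamma_k}\le\varepsilon$. So for $j\in I$, Proposition \ref{invariance} applies to $\phi=\partial_jf_s$, and bounds the corresponding term of \eqref{deriv} by a constant times $\tau^{-2\gamma_k}\varepsilon^{1/4}=\tau^{\gamma_k}$. Altogether $|sJ'(s)|\ll\tau^{\gamma_0}$, and so
$$
|J(\infty)-J(0)|\ll\int_0^\infty\tau(s)^{\gamma_0}\,\frac{ds}s\ll R^{-\gamma_0}.
$$
All the $a_j$ are positive, so $J(\infty)$ is the Haar integral of $f$, averaged over $\sigma$.

Take for $f$ the indicator function of the points at distance more than $R^2$ from $V_\sigma(\CC)$. A point of the curve in the support of $\kappa_0$ is within $O(R)$ of its projection to $K_\sigma$. The Gaussian at $s=0$ has variances at most $R^2$ in the $\mu$-metric. By Chebyshev's inequality, $J(0)\ll R^{-2}$. The theorem follows with $r=R^2$ and $\gamma=\gamma_0/2$.
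\end{proof}

\section{Lower bounds for the essential minimum}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu>\ess(V)$ be rational. By Theorem \ref{thm:dense} there are $r=r(n)$ and an embedding $\sigma$ such that at least half of $K_\sigma$ lies within distance $r$ of $V_\sigma(\CC)$. Let $Z\subset\op{Lie}G_\sigma=\CC^n$ be the preimage of the divisor of $F$. By Lelong's inequality, $Z$ has volume $\gg1$ in the ball of radius $2r$ around a lift of any such point. So the average of the volume measure of $Z$ under translation by $K_\sigma$ has mass $\gg1$ in the ball of radius $2r$ around $0$.

We now compute this average. Dividing $F$ by a monomial, we may assume that $0\in S$; this changes $N$ by an element of $\op{Pic}^0(A)$. Give $N$ a metric with invariant curvature, and consider the Ronkin function
$$
\mathcal R(u)=\int_{K_\sigma}\log\|F(u,k)\|\,dk,\qquad u\in\RR^t .
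$$
It is an average over $A$ of Ronkin functions of Laurent polynomials, so it is convex (see \cite{PR}). It is bounded above by $\max_{\chi\in S}u_\chi$ plus a constant. Hence its gradient in the coordinates $u_j$ has length at most $\max_{\chi\in S}\|\chi\|$.

By the Poincar\'e--Lelong formula, the averaged volume measure is a fixed linear combination of the Laplacian of $\mathcal R$ and the trace of $c_1(N)$, times Lebesgue measure. This trace is $g\mu\,N\cdot L^{g-1}/L^g$. Integrating over the ball, we get
$$
1\ll\max_{\chi\in S}\|\chi\|+\mu\,\frac{N\cdot L^{g-1}}{L^g}\le\mu\,\delta(F)+\sqrt{\mu\,\eta(F)}.
$$
Thus $\mu\,(\delta(F)+\eta(F))\gg1$. Now let $\mu$ decrease to $\ess(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}(1)]
Here the constants depend on $(G,L)$. Let $\mu>\ess(C)$ be rational; we may assume that it is small. Since $A$ is simple and $\eta_{\chi_1}$ is not torsion, the map $\op{End}(A)_\RR\to A(\Qb)\otimes\RR$ given by evaluation at $y_{\chi_1}$ is injective. Apply this to $\mathsf m^{1/2}$. The powers of $\mu$ cancel, and we get $\langle\mathsf my_{\chi_1},y_{\chi_1}\rangle\gg L\cdot C$. So \eqref{apriori} gives
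$$L\cdot C\ll\mu^{1/2}\deg C.$$

Let $\lambda>0$ be a small constant. Consider the equations with $S\subset[0,\lambda\mu^{-1/2}]^t$ and $N=L^{\otimes\lfloor\lambda/\mu\rfloor}$. Together with $0$ they form a vector space of dimension $\gg\mu^{-g-t/2}$. By Theorem \ref{thm:main}, none of them vanishes on $C$. They restrict to sections of a line bundle on $C$ of degree
$$\ll\mu^{-1/2}\deg C+\mu^{-1}L\cdot C\ll\mu^{-1/2}\deg C.$$
Hence $\mu^{-g-t/2}\ll\mu^{-1/2}\deg C$, as required.
\end{proof}

\section{Curves with very small points}\label{sec:ex}
The construction uses three points of an elliptic curve with the property that, whenever two of them meet modulo a prime, all three do. It is an arithmetic version of Hirzebruch's configuration of elliptic curves on an abelian surface \cite{Hi}.

Let $E$ be the curve $Y^2=X^3-2$, with the automorphism $\varpi(X,Y)=(\zeta_3X,Y)$. Let $y$ be a non-zero multiple of the non-torsion point $(3,5)$ such that $6$ divides the denominator of $X(y)$. For $k\ge1$ put $p_i=\varpi^i(ky)$, $i=0,1,2$. Let $G_k$ be the extension of $E$ by $\Gm^2$ with classes $\calO(p_1-p_0)$ and $\calO(p_2-p_0)$. The group $G=G_1$ satisfies the hypotheses of Theorem \ref{thm:curves}, because $\varpi-1$ and $\varpi^2-1$ are independent over $\ZZ$. In this section the constants depend on $y$, but not on $k$.

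The canonical rational sections of the two bundles embed $E\setminus\{p_0,p_1,p_2\}$ as a curve $C_k\subset G_k$. We normalize it to pass through the identity. The invariant forms restrict to a holomorphic form and two forms with independent residues, so $C_k$ is transverse. Let $\lambda_v$ be the N\'eron local height on $E$. It is invariant under $\varpi$, so on $C_k$ we have
\begin{equation}\label{uz}
u_{\chi_i,v}(z)=\pm\bigl(\lambda_v(z-p_i)-\lambda_v(z-p_0)\bigr).
\end{equation}

We restrict to the infinitely many $k$ for which $ky$ lies in a fixed compact arc of $E(\RR)\setminus\{0\}$. Write $ky=(X_0,Y_0)$, with $X_0=B/D^2$ in lowest terms. Then $6\mid D$, $B\asymp D^2$ and $\log D\asymp k^2$. Put $Q=B^3/(6^cD^3)$, where $c$ is a large integer independent of $k$.

\begin{prop}\label{points}
Let $k$ be large, let $\zeta$ be a root of unity, and let $z\in C_k$ satisfy $Y(z)=Y_0+\zeta Q$. Then $\hh_L(\pi z)\ll k^2$ and $h_{\chi_i}(z)\ll1/D$ for $i=1,2$.
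\end{prop}
\begin{proof}
The first bound holds because $Y(z)$ has Weil height $\ll\log D$.

At a finite place $E$ has potentially good reduction, so $\exp(-\lambda_v(z-z'))$ is an ultrametric distance. The three points $p_i$ are equidistant from each other. Hence \eqref{uz} vanishes, unless $z$ is closer to some $p_i$ than the $p_i$ are to each other. We check that it always vanishes.
\begin{itemize}
\item If $v\nmid BD$, then $Y(z)-Y_0$ is a unit, and $z$ is congruent to no $p_i$.
\item If $v\mid B$, then $z$ and the $p_i$ reduce to one point, at which $X$ is a local parameter. The mutual distance of the $p_i$ is $|X_0|_v$. The product of the three distances from $z$ is
$$|X(z)^3-X_0^3|_v=|Y(z)^2-Y_0^2|_v=|X_0|_v^3.$$
If one of them were smaller than $|X_0|_v$, the other two would equal $|X_0|_v$, which is impossible.
\item If $v\mid D$ and $v\nmid6$, use the parameter $X/Y$ at the origin. Its values at the $p_i$, and their differences, have absolute value $|D|_v$. If $z$ were closer than this to some $p_i$, then $|Y(z)/Y_0-1|_v<1$. But $|Q|_v=|Y_0|_v$.
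\item If $v\mid6$, then $|Y(z)|_v=|6|_v^{-c}|Y_0|_v$. Since $3\lambda_v=\log^+|Y|_v+O(1)$, for large $c$ the point $z$ is closer to the origin than the $p_i$ are. The three distances then agree.
\end{itemize}

At an infinite place $|Y(z)|\asymp D^3$, so $z$ is within $O(1/D)$ of the origin. The $p_i$ stay away from the origin. So the functions \eqref{uz} have bounded derivatives near the origin, where they vanish. They are therefore $O(1/D)$ at $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}(2)]
The classes of $G_k$ are $k$ times those of $G$. So there is an isogeny $\varphi:G\to G_k$ that is multiplication by $D$ on $E$ and by $Dk$ on $\Gm^2$. It multiplies $\hh_L$ by $D^2$, and each $h_{\chi_i}$ by $Dk$. Let $C$ be a component of $\varphi^{-1}(C_k)$. It is transverse, and by Proposition \ref{points},
$$
\ess(C)\ll\frac{k^2}{D^2}+\frac1{D^2k}\ll\frac{k^2}{D^2}.
$$
The isogeny has degree $D^4k^2$. So $\varphi^{-1}(C_k)$ has degree $\ll D^2k^2$ with respect to $L$, and $\ll D^3k$ with respect to the boundary. Thus $\deg C\ll D^3k$. Also $\deg C\to\infty$, by part (1). Since $k^2\asymp\log D$, the stated bound follows.

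Finally, a dimension count on the threefold $G$ gives $\omega(C)\ll(\deg C)^{1/2}$. Therefore
$$\ess(C)\,\omega(C)\ll k^{5/2}D^{-1/2}\longrightarrow0.\qedhere$$
\end{proof}

\begin{rem}
We have shown that the exponent in Theorem \ref{thm:curves}(1) is optimal only for this group, and we do not know whether the logarithm in part (2) is needed. Also, unlike the gap principles of \cite{GGK}, \cite{Hu} and \cite{HLY}, the bound of Theorem \ref{thm:main} does not grow with the Faltings height of $A$.
\end{rem}

\end{document}
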